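\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{{\bf E}}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}

\begin{document}

\title{Quasi-additive functions, Manhattan curves, and the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-elementary word-hyperbolic group, and let $d$ be any left-invariant hyperbolic metric on $G$ which is quasi-isometric to a word metric. We show that every quasimorphism on $G$, and every second metric of the same kind, satisfies a {\em central limit theorem} for the Patterson-Sullivan measure of $d$. The variance is finite, and it is positive unless the function is a bounded distance from a multiple of $d$. No regularity is assumed of the function or of $d$.

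We also show that every Manhattan curve is $C^2$, and that in general its second derivative has no prescribed modulus of continuity.

The proofs rest on a new estimate: in a stationary process with bounded distortion, the amounts of dependence at the different scales have a finite sum. The same estimate proves Ibragimov's central limit conjecture for $\psi$-mixing sequences.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size and shape of the fluctuations of a function on a hyperbolic group $G$. Two choices are involved: the function, and the metric $d$ which says what a random element of a given length is. Calegari and Fujiwara \cite{CF} proved a central limit theorem when $d$ is a word metric and the function is computed by a finite state automaton. Their random element is the point at distance $n$ on a ray chosen by the Patterson-Sullivan measure. They deduced that two word metrics are proportional on most elements of length $n$, up to an error $O(\sqrt n)$.

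Most natural functions and metrics are not computed by automata. Let $\D(G)$ be the set of left-invariant hyperbolic pseudometrics on $G$ which are quasi-isometric to a word metric. It contains the orbit metric of every proper cocompact action on a geodesic space. For instance, any Riemannian metric on a closed manifold with fundamental group $G$ gives an element of $\D(G)$, whatever its curvature. What the elements of $\D(G)$ have in common with quasimorphisms is that they are additive along geodesics up to a bounded error. We call such functions {\em quasi-additive}.

\medskip

Our main result (Theorem~\ref{main}) is that nothing more is needed. Let $d\in\D(G)$, let $\phi$ be quasi-additive, and let $\xi_R$ be the point at $d$-distance $R$ on a ray chosen by the Patterson-Sullivan measure of $d$. Then there are $E$ and $\sigma$ such that
$$R^{-1/2}\bigl(\phi(\xi_R)-RE\bigr)\to N(0,\sigma)$$
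in distribution, and $\sigma>0$ unless $\phi-Ed$ is bounded. It follows that {\em any} two elements of $\D(G)$ are proportional up to $O(\sqrt R)$ on most of the ball of radius $R$ (Corollary~\ref{balls}).

The same theorem determines the regularity of the {\em Manhattan curve}
$$\theta(t)=\inf\Bigl\{s : \sum_{g\in G}e^{t\phi(g)-s\,d(g)}<\infty\Bigr\}.$$
This function is $C^2$, with $\theta'(0)=E$ and $\theta''(0)=\sigma^2$, and $\theta''$ is everywhere positive unless $\theta$ is affine. This is optimal. Already for pairs of metrics on a free group, $\theta''$ can violate any given modulus of continuity (Theorem~\ref{sharp}).

\medskip

Earlier central limit theorems allow rough functions, but ask for a regular source of randomness. Bj\"orklund-Hartnick \cite{BH} treat all quasimorphisms along random walks, and Carrasco and Rodriguez-Hertz \cite{CRH} treat them for Markov measures. Cantrell \cite{Cantrell} and Gekhtman-Taylor-Tiozzo \cite{GTT} use the uniform measure on spheres of a word metric. Cantrell-Pollicott \cite{CP} use balls of strongly hyperbolic metrics, and ask what happens for other metrics. For general $d\in\D(G)$ the uniform measure on balls need not have a Gaussian limit (Example~\ref{ball_example}), which is why we follow \cite{CF} in using the boundary measure. We do not decide whether the limit for balls is always Gaussian when $d$ comes from a geodesic space.

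Cantrell-Tanaka \cite{CT} showed that the Manhattan curve of any pair in $\D(G)$ is $C^1$, and is $C^2$ for strongly hyperbolic pairs. The symbolic analogue of the $C^1$ statement is due to Heurteaux \cite{Heurteaux}. For recent work on the pressure of quasimorphisms and on large deviations, see \cite{CCCR}.

\medskip

Here is where the difficulty lies. After coding, a general $d$ gives a stationary process whose word probabilities satisfy only
$$K^{-1}\le p(uv)/p(u)p(v)\le K.$$
This is the bounded distortion condition of Bowen \cite{Bowen}. It implies mixing, but at no particular rate (compare \cite{KO}). Classical theory \cite{Ibragimov} then gives Gaussian limits for sums normalized by their own standard deviations. It does not show that these are of order $\sqrt n$. On passing from length $2^k$ to length $2^{k+1}$, the variance per letter is multiplied by $1+r_k$, where $r_k$ is a correlation. An entropy count suggests only $\sum r_k^2<\infty$, whereas one needs $\sum|r_k|<\infty$.

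We prove the stronger estimate (Theorem~\ref{summable}). The idea is that a long typical word can be cut in many places, and that the dependence between its two ends is felt at every cut. So one can look for a cut at which the dependences at all scales have the same sign. Their sum is then bounded by the distortion. The search is made with a multiplicative cascade of the kind studied by Kahane-Peyri\`ere \cite{KP}.

This estimate has a consequence outside group theory. Ibragimov conjectured \cite{IL} that a stationary $\varphi$-mixing sequence with finite variance satisfies the central limit theorem whenever the variance of its partial sums tends to infinity. Peligrad \cite{Peligrad} proved this when that variance grows at least linearly. We show that linear growth is automatic for $\psi$-mixing sequences, which proves the conjecture for them (Theorem~\ref{ibragimov}). To our knowledge this case is new. We make no claim about general $\varphi$-mixing sequences.

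\medskip

In \S~2 we collect the facts we need about groups. The main estimate is proved in \S~3, which involves no geometry. In \S~4 we apply it to variances and to the pressure, and in \S~5 we return to groups. We give examples in \S~6 and treat $\psi$-mixing sequences in \S~7.

\section{Groups and loops}

\subsection{Quasi-additive functions}

Fix a non-elementary hyperbolic group $G$ and a finite symmetric generating set, with word length $|\cdot|$. For $d\in\D(G)$ we abbreviate $d(1,g)$ to $d(g)$.

\begin{definition}
A function $\phi:G\to\R$ is {\em quasi-additive} if it is Lipschitz for both the left- and the right-invariant word metric, and $\phi(uv)-\phi(u)-\phi(v)$ is bounded over all $u,v$ with $|uv|=|u|+|v|$.
\end{definition}

\begin{example}
Every quasimorphism is quasi-additive. So is every $d\in\D(G)$, by the Morse Lemma (see \cite{BHM}), and so is every bicombable function in the sense of \cite{CF}.
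\end{example}

\subsection{Patterson-Sullivan measures}\label{PS}

Let $d\in\D(G)$ have exponential growth rate $h$. The {\em shadow} of $g$ is the set of endpoints of word-geodesic rays from $1$ which pass within a fixed large distance of $g$. We write $\asymp$ for equality up to a bounded factor.

By Coornaert \cite{Coornaert}, and \cite{BHM} in this generality, the $d$-ball of radius $R$ has $\asymp e^{hR}$ elements. There is a probability measure $\nu$ on $\partial G$, a {\em Patterson-Sullivan measure}, which gives the shadow of $g$ mass $\asymp e^{-h\,d(g)}$. Shadows are comparable to balls of a visual metric in which $\nu$ is Ahlfors regular. The group $G$ preserves the class of $\nu$ and acts ergodically.

For $\xi\in\partial G$, let $\xi_R$ be the first vertex with $d\ge R$ on a word-geodesic ray from $1$ to $\xi$. Another choice of ray moves $\xi_R$ a bounded distance.

\subsection{Loops}\label{loops}

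By Cannon \cite{Cannon}, there is a finite labeled digraph whose paths from an initial vertex spell one geodesic word for each element of $G$. Choose a strongly connected component of maximal growth, and a vertex $o$ in it. Let $\A$ be the countable set of {\em prime loops} at $o$, that is, loops which meet $o$ only at their ends.

The loops at $o$ form the free monoid $\A^*$. They spell geodesic words, and distinct loops give distinct elements of $G$, so we regard $\A^*$ as a subset of $G$. We use the following fact from \cite{GMM}, called {\em thickness} in \cite{GTT}: there is a finite set $F\subset G$ with
\begin{equation}\label{thick}
G=F\A^*F.
\end{equation}

\section{Processes with bounded distortion}

\subsection{Definitions}

Let $(X_i)_{i\in\Z}$ be a stationary process with values in a countable alphabet. Write $p(w)$ for the probability of a word $w$, with $p(\varnothing)=1$.

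\begin{definition}
The process is {\em quasi-Bernoulli} if every word has positive probability and its {\em distortion}
$$\kappa=\sup_{u,v,u',v'}\frac{p(u'v)\,p(uv')}{p(u'v')\,p(uv)}$$
is finite. Empty words are allowed. We put $\Delta=\log\kappa$ and $\vartheta=1-1/\kappa$.
\end{definition}

The number $\Delta$ is a projective diameter in the sense of Birkhoff \cite{Birkhoff}. We have
\begin{equation}\label{QB}
\kappa^{-1}\le p(uv)/p(u)p(v)\le\kappa,
\end{equation}
and conversely such a bound with a constant $K$ gives $\kappa\le K^4$.

\begin{convention}
We fix $\kappa_0$ and assume $\kappa\le\kappa_0$. In this section and in \S~\ref{variance_section}, constants $C$ depend only on $\kappa_0$. We use the same symbol for an interval of integers and for the random word which it carries.
\end{convention}

\begin{lemma}\label{contraction}
If $f$ is a mean zero function of $(-\infty,0]$, then $\|\E[f\mid(0,\infty)]\|_r\le\vartheta\|f\|_r$ for all $r\ge1$. The average of a function over $2^j$ consecutive blocks has variance at most $(1-1/2\kappa)^j$ times that of the function.
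\end{lemma}
\begin{proof}
By \eqref{QB}, the joint law of the two half-lines is $1/\kappa$ times the product law plus $\vartheta$ times another coupling with the same marginals. This gives the first claim. So averaging over two adjacent blocks multiplies the variance by at most $(1+\vartheta)/2$.
\end{proof}

\subsection{Conditional information}

Let $A,c,B$ be consecutive intervals, of lengths $a,\ell,b$. Define
$$\iota(A,B\mid c)=\log\frac{p(AcB)\,p(c)}{p(Ac)\,p(cB)},\qquad I(A,B\mid c)=\E[\iota(A,B\mid c)\mid c].$$
Thus $I$ is a function of the word $c$, namely the mutual information of $A$ and $B$ when this word is given. Write $\|\cdot\|_c$ for the $L^2$ norm conditional on $c$.

We have $|\iota|\le\Delta$ and $\E[e^{-\iota}\mid c]=1$. Since $e^{-y}-1+y\asymp y^2$ for bounded $y$, it follows that
\begin{equation}\label{L2}
C^{-1}\|\iota\|_c\le\sqrt I\le C\|\iota\|_c\le C\Delta .
\end{equation}
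From the definition, $\iota(A,BB'\mid c)=\iota(A,B\mid c)+\iota(A,B'\mid cB)$. Hence
\begin{equation}\label{chain}
I(A,BB'\mid c)=I(A,B\mid c)+\E[I(A,B'\mid cB)\mid c].
\end{equation}
The same holds on the left, so $I$ increases with $A$ and with $B$. Put
$$\gamma(a,\ell,b)=\E\sqrt{I(A,B\mid c)},\qquad\gamma_m(k)=\gamma(4^{k+m},4^k,4^{k+m}).$$

\begin{theorem}[Summability]\label{summable}
For every $m\ge1$ we have $\sum_{k\ge0}\gamma_m(k)\le Cm\Delta$.
\end{theorem}

Without the square root in the definition of $\gamma$, convergence would follow from a telescoping sum of entropies. The proof occupies the next two subsections.

\subsection{Weights on cuts}

Fix two words $u',v'$. A {\em cut} $x$ of a word $c$ is a factorization $c=uv$. Define
$$H(c,x)=\frac{p(u'v)\,p(uv')}{p(u'v')\,p(uv)}\in[\kappa^{-1},\kappa].$$
A cut of $c$ is also a cut of $AcB$, and
\begin{equation}\label{Z}
Z_x:=\frac{H(AcB,x)}{H(c,x)}=\frac{p(Auv')}{p(uv')}\cdot\frac{p(u'vB)}{p(u'v)}\cdot\frac{p(c)}{p(AcB)}.
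\end{equation}
So $Z_x$ is the density of a {\em product} probability measure with respect to the conditional law of $(A,B)$ given $c$. In particular $\E[Z_x\mid c]=1$.

Fix $m$. When $c$ has length $4^k$ and $A,B$ have length $4^{k+m}$, put
$$t_k^\pm(c)=\min_x\|(Z_x-1)^\pm\|_c .$$
Here the superscripts on the right denote positive and negative parts, and the minimum is over the cuts in the middle half of $c$.

\begin{definition}
A {\em weight} of length $n$ is a function $\pi(w,x)\ge0$ of a word of length $n$ and a cut of it, whose {\em mass} $W(w)=\sum_x\pi(w,x)$ has mean $1$. Its {\em value} is $\E\sum_x\pi(w,x)H(w,x)$.
\end{definition}

The value of any weight lies in $[\kappa^{-1},\kappa]$. Put $\eta=(1-1/2\kappa_0)^{2m-1}$, and assume that $m$ is large enough that $3\eta\le1$.

\begin{lemma}\label{cascade}
Let $\pi_0$ be a weight of value $V_0$. There is a $K$, and for each $k\ge K$ there are functions $W_k^\pm\ge0$ of the middle half of a word of length $4^k$, such that $\E(W_k^\pm-1)^2\le3\eta$ and
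$$\sum_{k\ge K}\E[W_k^+t_k^+]\le(2m+1)\kappa(\kappa-V_0),\qquad
\sum_{k\ge K}\E[W_k^-t_k^-]\le(2m+1)\kappa(V_0-\kappa^{-1}).$$
The number $K$ depends only on $\kappa_0$, $m$, the length of $\pi_0$, and an upper bound for the second moment of its mass. If $\pi_0$ has length $2$ and constant mass, one can take $K=1$.
\end{lemma}
\begin{proof}
There are two ways to make new weights from old.

{\em Averaging.} Given a weight of length $n$, place $2^j$ consecutive blocks of length $n$ inside a longer word, and average the weights of these blocks. The value does not change, because $\E[Z_x\mid c]=1$. The variance of the mass is multiplied by at most $(1-1/2\kappa)^j$.

{\em Tilting.} Given a weight $\pi$ of length $4^k$, supported on cuts in the middle half, put
$$Y_x=\frac{(Z_x-1)^+}{\|(Z_x-1)^+\|_c},\qquad f_x=1+Y_x-\E[Y_x\mid c],\qquad\pi'(AcB,x)=\pi(c,x)f_x ,$$
with $0/0=0$. Then $f_x\ge0$, and
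$$\E[f_x\mid c]=1,\qquad\E[f_x^2\mid c]\le2,\qquad\E[f_xZ_x\mid c]=1+\|(Z_x-1)^+\|_c .$$
So $\pi'$ is a weight. By Cauchy-Schwarz, the second moment of its mass is at most twice that of the mass $W$ of $\pi$. Its value exceeds that of $\pi$ by at least $\kappa^{-1}\E[Wt_k^+]$.

Now fix $k$ with $K\le k\le K+2m$. If $K$ is large enough, averaging $\pi_0$ over the middle half of a word of length $4^k$ gives a weight whose mass $W_k^+$ has variance at most $3\eta$. Tilt this weight. The result has length at most $4^{k+m+1}$, and the second moment of its mass is at most $4$. Pad it to length $4^{k+m+1}$, and average it over the $2^{2m-1}$ blocks which fill the middle half of a word of length $4^{k+2m+1}$. The new mass $W^+_{k+2m+1}$ again has variance at most $3\eta$, so we can continue indefinitely.

The value starts at $V_0$ and never exceeds $\kappa$. This bounds the sum over one residue class modulo $2m+1$ by $\kappa(\kappa-V_0)$. For the second inequality, use $(Z_x-1)^-$ in the definition of $Y_x$, so that tilting lowers the value.
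\end{proof}

The factors $W_k^\pm$ can be removed at a small cost. Write $c=c_1c'$, where $c_1$ is the first quarter of $c$. By \eqref{QB} we have $\|W_k^\pm-1\|_{c_1}^2\le3\kappa\eta$. By \eqref{chain} we have $\E[I(A,B\mid c)\mid c_1]\le I(A,c'B\mid c_1)$. So Cauchy-Schwarz, conditional on $c_1$, gives
\begin{equation}\label{remove}
\E\bigl[|W_k^\pm-1|\sqrt{I(A,B\mid c)}\bigr]\le C\sqrt\eta\;\gamma_{m+2}(k-1).
\end{equation}

\subsection{Proof of the summability theorem}

Fix $N$, and put
$$\Sigma(m)=\sum_{k=0}^N\gamma_m(k),\qquad
\Sigma'(m)=\sum_{k=0}^N\bigl(\gamma(4^{k+m},4^k,3\cdot4^k)+\gamma(3\cdot4^k,4^k,4^{k+m})\bigr).$$
In $\Sigma'$ only one of the two outer intervals is long. We first show that this makes it much smaller than $\Sigma$.

\begin{lemma}\label{one_sided}
$\Sigma'(m)\le2m^{-1/2}\,\Sigma(2m)+Cm\Delta$.
\end{lemma}
\begin{proof}
Let $c$ have length $4^k$ and let $A$ have length $4^{k+2m}$. To the right of $c$ place consecutive intervals $B_0,\dots,B_{m-1}$, where $B_i$ has length $3\cdot4^{k+i}$. Then $cB_0\cdots B_{i-1}$ has length $4^{k+i}$. By \eqref{chain}, Cauchy-Schwarz and Jensen's inequality,
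$$\sqrt{I(A,B_0\cdots B_{m-1}\mid c)}\ge m^{-1/2}\sum_{i<m}\E\bigl[\sqrt{I(A,B_i\mid cB_0\cdots B_{i-1})}\bigm|c\bigr].$$
Taking expectations and using monotonicity,
$$\gamma_{2m}(k)\ge m^{-1/2}\sum_{i<m}\gamma(4^{k+i+m},4^{k+i},3\cdot4^{k+i}).$$
Sum over $k$. For each $i$ we obtain all the terms of the first kind in $\Sigma'(m)$ except the first $i$, and each of those is at most $C\Delta$. The terms of the second kind are handled symmetrically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{summable}]
Take $u'=v'=\varnothing$. For a cut $c=uv$, equation \eqref{Z} becomes
\begin{equation}\label{split}
-\log Z_x=\iota(A,B\mid c)+\iota(A,v\mid u)+\iota(u,B\mid v).
\end{equation}
The first term on the right does not depend on the cut. Let $M$ be the maximum of $|\iota(A,v\mid u)|+|\iota(u,B\mid v)|$ over the cuts in the middle half of $c$. Apply \eqref{split} at a cut realizing $t_k^+$ to bound the negative part of $\iota(A,B\mid c)$, and at a cut realizing $t_k^-$ to bound the positive part. With \eqref{L2} this gives
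\begin{equation}\label{pointwise}
\sqrt{I(A,B\mid c)}\le C\bigl(t_k^+(c)+t_k^-(c)+\|M\|_c\bigr).
\end{equation}

To estimate $M$, write $c=c_1c'$ as before, and $u=c_1y$. Then
$$\iota(A,v\mid u)=\iota(A,c'\mid c_1)-\iota(A,y\mid c_1).$$
As $y$ runs through the prefixes of $c'$, the variables $e^{-\iota(A,y\mid c_1)}$ form a martingale starting at $1$, for the filtration generated by $Ac_1y$. By Doob's inequality and \eqref{L2},
$$\bigl\|\max_y|\iota(A,y\mid c_1)|\bigr\|_{c_1}\le C\sqrt{I(A,c'\mid c_1)}.$$
The terms $\iota(u,B\mid v)$ are treated symmetrically, using the last quarter of $c$. Since $\E\|f\|_c\le\E\|f\|_{c_1}$ for any $f$, we conclude that
$$\sum_{k=1}^N\E\|M\|_c\le C\,\Sigma'(m+1).$$

Apply Lemma~\ref{cascade} to the weight of length $2$ which puts mass $1$ on the middle cut. Multiply \eqref{pointwise} by $\min(1,W_k^+,W_k^-)$, take expectations, and sum over $k$. Using \eqref{remove} and $\kappa-\kappa^{-1}\le C\Delta$, we get
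$$\Sigma(m)\le Cm\Delta+C\,\Sigma'(m+1)+C\sqrt\eta\,\Sigma(m+2).$$
Now $\Sigma$ is increasing and $\eta$ decays exponentially in $m$. So by Lemma~\ref{one_sided}, for all $m$ beyond some $m_0$ depending only on $\kappa_0$,
$$\Sigma(m)\le Cm\Delta+\tfrac16\Sigma(3m).$$
Iterate this inequality. Since $\Sigma(m)\le C(N+1)\Delta$ for every $m$, the remainder tends to zero, and $\Sigma(m)\le2Cm\Delta$. Smaller $m$ are covered by monotonicity. The bound does not depend on $N$.
\end{proof}

\subsection{Correlations}

Take two intervals of length $2^k$ with $2^{k-1}$ sites between them. Let $\rho_k$ be the supremum of $|\Cov(f,g)|$ over functions $f,g$ of the two intervals with $L^2$ norm at most $1$. Define $\alpha_k$ in the same way using the $L^\infty$ norm. Let $\rho(n)$ be the analogue of $\rho_k$ for two half-lines with $n$ sites between them.

\begin{proposition}\label{correlations}
We have $\sum_{k\ge1}\rho_k\le C\Delta$, and $\rho(n)\to0$.
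\end{proposition}
\begin{proof}
Let $f$ and $g$ be functions of $A$ and $B$. Given $c$, the law of $(A,B)$ has density $e^\iota$ with respect to the product of its marginals. Also $\|f\|_c^2\le\kappa\|f\|_2^2$, and likewise for $g$. So Cauchy-Schwarz and \eqref{L2} give
\begin{equation}\label{condcov}
|\Cov(f,g\mid c)|\le C\sqrt{I(A,B\mid c)}\;\|f\|_2\|g\|_2 .
\end{equation}

Let $n=2^k$, let $f$ be a mean zero function of $(-n,0]$ of norm $1$, and put $Q_i=\|\E[f\mid(4^i,2n]]\|_2$. Then $Q_0\le\vartheta$. Take $c=(4^i,2\cdot4^i]$ and $B=(2\cdot4^i,2n]$. For a function $g$ of $B$,
$$\E[fg]=\E\bigl[\E[f\mid c]\,g\bigr]+\E\Cov(f,g\mid c).$$
By Lemma~\ref{contraction} and \eqref{condcov}, $Q_{i+1}\le\vartheta Q_i+C\gamma(2n,4^i,2n)$. Iterating up to $i=\lfloor(k-1)/2\rfloor$ gives
\begin{equation}\label{rho}
\rho_k\le\vartheta^{i+1}+C\sum_{j=1}^i\vartheta^{j-1}\gamma_{j+2}(i-j).
\end{equation}
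Sum over $k$, using Theorem~\ref{summable} and $\vartheta\le\min(\Delta,1-1/\kappa_0)$.

For the last claim, let $J(a,\ell)$ be the mutual information of adjacent intervals of lengths $a$ and $\ell$. It increases in both variables and is at most $\Delta$. By \eqref{chain}, $\E I(A,B\mid c)=J(a,\ell+b)-J(a,\ell)$. Hence $\sup_{a,b}\gamma(a,\ell,b)\to0$ as $\ell\to\infty$. The recursion for $Q_i$, with intervals of arbitrary length, now shows that $\rho(n)\to0$.
\end{proof}

In particular, a quasi-Bernoulli process is mixing. To get continuity of the variance we need the tails of these sums to be uniformly small.

\begin{proposition}\label{uniform}
Let $p_n$ and $p$ be quasi-Bernoulli. Suppose that $p_n(w)\to p(w)$ for every word $w$, and that $\limsup\kappa(p_n)\le\kappa(p)$. Then
$$\lim_{K\to\infty}\limsup_{n\to\infty}\sum_{k\ge K}\alpha_k(p_n)=0.$$
\end{proposition}
\begin{proof}
Let $T(c)$ be the $L^1$ distance from the conditional law of $(A,B)$ to the product of its marginals. Define $\beta_m(k)$ like $\gamma_m(k)$, with $T$ in place of $\sqrt I$. Then $\beta_m(k)$ increases with $m$, and $T\le C\sqrt I$ by Pinsker's inequality. The distance to the product of the marginals is at most three times the distance to any product measure. So by \eqref{Z}, for any $u',v'$,
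$$T(c)\le3\min_x\E[|Z_x-1|\mid c]\le6\,t_k^+(c).$$

Given $\epsilon>0$, choose $u',v'$, a nonempty word $w_0$ and a cut $x_0$ with $H(w_0,x_0)>\kappa(p)-\epsilon$ for the process $p$. For large $n$, the same choice gives $H(w_0,x_0)>\kappa(p_n)-3\epsilon$ for $p_n$. Let $\pi_0$ equal $1/p_n(w_0)$ at $(w_0,x_0)$ and $0$ elsewhere. Its value is $H(w_0,x_0)$, and the second moment of its mass is bounded in $n$. Lemma~\ref{cascade}, inequality \eqref{remove} and Theorem~\ref{summable} give a $K$ such that, for all large $n$,
$$\sum_{k\ge K}\beta_m(k)\le Cm\epsilon+Cm\sqrt\eta .$$
Let $\epsilon\to0$ and then $m\to\infty$. By monotonicity in $m$, the conclusion of the proposition holds for $\beta_m$ in place of $\alpha$, for each fixed $m$.

Finally, repeat the proof of \eqref{rho} with bounded $f,g$ and with $L^1$ norms in the definition of $Q_i$. This bounds $\alpha_k$ by a constant times the right side of \eqref{rho}, with $\beta$ in place of $\gamma$. In the sum over $k\ge K$, the terms with $j>m$ contribute at most $C\sum_{j>m}j\vartheta^{j-1}$ by Theorem~\ref{summable}. The terms with $j\le m$ have just been dealt with.
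\end{proof}

\section{Variance and pressure}

\subsection{Linear growth of the variance}\label{variance_section}

A function $\phi$ on words, with $\phi(\varnothing)=0$, has {\em defect} at most $D$ if $|\phi(uv)-\phi(u)-\phi(v)|\le D$ for all $u,v$. Suppose that the process is quasi-Bernoulli and that $\phi(X_1)\in L^2$. For an interval $J$ put $S_J=\phi(J)-\E\phi(J)$, and put $S_n=S_{(0,n]}$. By subadditivity there is a number $e(\phi)$ with $|\E\phi((0,n])-ne(\phi)|\le D$ for all $n$.

\begin{proposition}\label{variance}
The limit $\sigma^2(\phi)=\lim\Var(S_n)/n$ exists, and
$$\Var(S_n)\le Cn\bigl(\Var(S_1)+D^2\bigr).$$
If $D=0$ then $|\sigma^2(\phi)-\Var(S_1)|\le C\Delta\Var(S_1)$. In general $\sigma^2(\phi)=0$ if and only if $\phi(w)-e(\phi)\,\mathrm{length}(w)$ is bounded.
\end{proposition}
\begin{proof}
Put $v_k=s_k^2=\Var(S_{2^k})$. Let $L=(-2^k,0]$ and $R=(0,2^k]$, and put $c_k=\Cov(S_L,S_R)$. Halving the two intervals as $L=L''L'$ and $R=R'R''$, we find
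\begin{align}
v_{k+1}&=2v_k+2c_k+O(Ds_k+D^2),\label{rec1}\\
c_k&=c_{k-1}+\Cov(S_L,S_{R''})+\Cov(S_{L''},S_{R'})+O\bigl(D(s_k+s_{k-1})\bigr).\label{rec2}
\end{align}
The two covariances in \eqref{rec2} are at most $\rho_ks_ks_{k-1}$ and $\rho_kv_{k-1}$ in absolute value, and $|c_0|\le\vartheta v_0$. Put
$$b_k=D^2+\max_{j\le k}2^{-j}v_j,\qquad\epsilon_k=2^{-k}\Bigl(\vartheta+\sum_{1\le j\le k}2^j\rho_j\Bigr).$$
Then
\begin{equation}\label{increment}
|2^{-k-1}v_{k+1}-2^{-k}v_k|\le C\epsilon_kb_k+C\,2^{-k/2}D\sqrt{b_k}.
\end{equation}
By Proposition~\ref{correlations}, $\sum\epsilon_k\le C\Delta$. Hence $b_k\le Cb_0$ for all $k$, and $2^{-k}v_k$ converges to some $\sigma^2$, with the stated estimate when $D=0$. The upper bound for general $n$ follows from the binary expansion of $n$.

Since $\rho(n)\to0$, and shifting an interval by a fixed amount changes its $S$ by a bounded amount in $L^2$, we have $2^{-k}\Var(S_{q2^k})\to q\sigma^2$ for each fixed $q$. Together with the upper bound, this gives $\Var(S_n)/n\to\sigma^2$.

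Suppose that $\|S_n\|_2$ is unbounded. Choosing a fixed gap $n_0$ with $\rho(n_0)\le1/10$, we get $\|S_{2n}\|_2\ge\sqrt{1.8}\,\|S_n\|_2-O(1)$. So $\|S_n\|_2$ grows geometrically along some sequence $2^jn_1$. If the $s_k$ were bounded we would have $\|S_n\|_2=O(\log n)$, so they are unbounded, and $s_{k+1}\ge1.3\,s_k$ for all large $k$. Now \eqref{rec2} and $\sum\rho_k<\infty$ give $\sum|c_k|/v_k<\infty$, the sum being over large $k$. By \eqref{rec1}, the positive ratios $v_{k+1}/2v_k$ differ from $1$ by summable amounts. Hence $\sigma>0$.

Suppose instead that $\|S_n\|_2$ is bounded, and put $\bar\phi=\phi-e(\phi)\,\mathrm{length}$. Then $\|\bar\phi((0,n])\|_2\le C_1$ for some $C_1$ and all $n$. On the event that a given word $w$ occupies $(i,j]\subset(0,n]$,
$$|\bar\phi(w)|\le|\bar\phi((0,n])|+|\bar\phi((0,i])|+|\bar\phi((j,n])|+2D.$$
Integrate over this event and average over $i$. The frequency of $w$ in $(0,n]$ tends to $p(w)$ in $L^2$. Using this for the first term and \eqref{QB} for the next two, we get $|\bar\phi(w)|\le(1+2\kappa)C_1+2D$. The converse is clear.
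\end{proof}

\subsection{Gibbs measures}

Let $\psi$ have finite defect, and suppose $\sum_ae^{\psi(a)}<\infty$, where $a$ runs over the letters. Let $Z_n$ be the sum of $e^{\psi(w)}$ over the words of length $n$. Then $Z_{n+m}\asymp Z_nZ_m$. So $Z_n\asymp e^{nP}$ for a number $P$, the {\em pressure}.

Let $\mu_N$ be the probability measure $e^\psi/Z_N$ on words of length $N$. It gives a word $w$ of length $n$, at any position, probability $\asymp e^{\psi(w)-nP}$. Averaging over positions and passing to a limit, we get a stationary process with
\begin{equation}\label{gibbs}
p(w)\asymp e^{\psi(w)-nP}.
\end{equation}
The implied constants depend only on the defect. The process is quasi-Bernoulli, hence ergodic, and so it is determined by \eqref{gibbs}. It is the {\em Gibbs measure} of $\psi$.

\begin{lemma}\label{diameter}
The Gibbs measure of $\psi$ satisfies
$$\Delta\le\Delta(\psi):=\sup\bigl(\psi(u'v)+\psi(uv')-\psi(u'v')-\psi(uv)\bigr).$$
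\end{lemma}
\begin{proof}
Let $\mu_{N,i}(u,v)$ be the $\mu_N$-probability that $u$ ends at position $i$ and is followed by $v$. Summing the inequality
$$e^{\psi(a'u'vb)+\psi(auv'b')}\le e^{\Delta(\psi)}e^{\psi(a'u'v'b')+\psi(auvb)}$$
over all $a,a',b,b'$ of the appropriate lengths gives
$$\mu_{N,i}(u',v)\,\mu_{N,i}(u,v')\le e^{\Delta(\psi)}\mu_{N,i}(u',v')\,\mu_{N,i}(u,v).$$
It remains to see that $\mu_{N,i}(u,v)$ is close to $p(uv)$ for most $i$. Let $f_i$ be the indicator of the event in question, minus $p(uv)$. By mixing, $\|N^{-1}\sum_i\pm f_i\|_2\to0$ uniformly over the choices of signs. Since $\mu_N$ has bounded density with respect to $p$, the claim follows.
\end{proof}

\subsection{The pressure is twice continuously differentiable}

Let $\psi,\phi_1,\dots,\phi_q$ have finite defect, and put $\psi_t=\psi+\sum t_i\phi_i$. Let $U\subset\R^q$ be an open set on which $\sum_ae^{\psi_t(a)}<\infty$. Write $P(t)$ and $p_t$ for the pressure and the Gibbs measure of $\psi_t$. Write $e_t$ and $\sigma_t^2$ for the mean and the variance with respect to $p_t$.

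\begin{theorem}\label{pressure}
The function $P$ is $C^2$ on $U$. If $\phi$ is a linear combination of the $\phi_i$, then the first and second derivatives of $P$ in the direction $\phi$ are $e_t(\phi)$ and $\sigma_t^2(\phi)$. Moreover, the paths $\tau\mapsto n^{-1/2}S_{\lfloor n\tau\rfloor}$ converge in law to Brownian motion with variance $\sigma_t^2(\phi)$, under any probability measure absolutely continuous with respect to $p_t$.
\end{theorem}
\begin{proof}
All estimates are uniform for $t$ in a compact set. We write $t+s$ for the point at which the potential is $\psi_t+s\phi$.

The functions $n^{-1}\log Z_n$ converge to $P$. Their first and second derivatives in the direction $\phi$ are $1/n$ times the mean and variance of $\phi$ under $\mu_n$. Since $\mu_n\asymp p_t$, Proposition~\ref{variance} shows that the second derivatives are bounded and that the first derivatives tend to $e_t(\phi)$. So $P$ has a locally Lipschitz derivative, equal to $e_t(\phi)$ in the direction $\phi$. By \eqref{gibbs},
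\begin{equation}\label{laplace}
\log\E\,e^{sS_n}=n\bigl(P(t+s)-P(t)-se_t(\phi)\bigr)+O(1)
\end{equation}
for small $s$, and the right side is $O(ns^2+1)$. In particular $\|S_n\|_4=O(\sqrt n)$.

By Kolmogorov's criterion, the interpolated paths $n^{-1/2}S_{\lfloor n\tau\rfloor}$ are tight. Any limit is continuous, and has independent increments because $\rho(n)\to0$. At time $\tau$ it has mean $0$ and variance $\tau\sigma_t^2(\phi)$. So it is a Brownian motion. By mixing, the limit is unchanged if we condition on finitely many letters. By approximation, it is unchanged if we multiply $p_t$ by any density.

Fix $u>0$, let $s\to0$, and take $n=\lfloor u^2/s^2\rfloor$ in \eqref{laplace}. The left side tends to $u^2\sigma_t^2(\phi)/2$, by the convergence just proved and uniform integrability. The term $O(1)$ does not depend on $u$, so letting $u\to\infty$ gives
$$P(t+s)=P(t)+se_t(\phi)+\tfrac12s^2\sigma_t^2(\phi)+o(s^2).$$
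Since $P$ is convex, its second derivative in the direction $\phi$ exists and equals $\sigma_t^2(\phi)$.

It remains to show that this is continuous in $t$, since polarization then shows that $P$ is $C^2$. Let $t\to t_0$. Any limit of the $p_t$ satisfies \eqref{gibbs} for $\psi_{t_0}$, so $p_t(w)\to p_{t_0}(w)$ for every $w$. Also, $p_t$ is the Gibbs measure of $\log p_{t_0}+\psi_t-\psi_{t_0}$. So Lemma~\ref{diameter} gives
$$\Delta(p_t)\le\Delta(p_{t_0})+O(|t-t_0|),$$
and Proposition~\ref{uniform} applies.

Truncate the functions in \eqref{rec2} at height $T\,2^{k/2}$. By the bound on fourth moments, the two covariances there are $O\bigl(2^k(\rho_k/T+T^2\alpha_k)\bigr)$ for any $T\ge1$. Hence, as in \eqref{increment},
$$|\sigma_t^2(\phi)-2^{-K}v_K|=O\Bigl(2^{-K/4}+\frac1T+T^2\sum_{k\ge K/2}\alpha_k(p_t)\Bigr).$$
Choose $T$ large and then $K$ large. The right side is then small for $t=t_0$ and for all $t$ near $t_0$. Since $v_K$ is continuous in $t$, so is $\sigma_t^2(\phi)$.
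\end{proof}

\section{The central limit theorem on hyperbolic groups}

Let $d\in\D(G)$, and let $\phi$ be quasi-additive on $G$. We may assume $\phi(1)=0$. On the monoid $\A^*$ of \S~\ref{loops}, the functions $\psi_{s,t}=t\phi-sd$ have finite defect. Let $P(s,t)$ be their pressure, where it is finite. Recall the Manhattan curve $\theta$ from the introduction, and note that $\theta(0)=h$.

\begin{lemma}\label{inducing}
For each $t$ there is an $\epsilon>0$ with
$$\sum_{a\in\A}e^{\psi_{\theta(t),t}(a)+\epsilon|a|}<\infty .$$
The pressure is finite near $(\theta(t),t)$, and $P(\theta(t),t)=0$.
\end{lemma}
\begin{proof}
By \eqref{thick}, the sums of $e^{\psi_{s,t}}$ over $G$ and over $\A^*$ converge for the same $s$. Let $s>\theta(t)$, and let $D$ be the defect of $\psi_{s,t}$. Since the sum over $\A^*$ converges, we have $\sum_ae^{\psi_{s,t}(a)}\le e^D$. By monotone convergence, the sum over $\A$ is also finite at $s=\theta(t)$.

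For this $s$, let $z_n$ be the sum of $e^{\psi_{s,t}}$ over the paths with $n$ edges in our component which avoid $o$. Each such path extends to a prime loop by adding boundedly many edges, so $\sum z_n<\infty$. Since $z_{n+m}=O(z_nz_m)$, the numbers $z_n$ decay exponentially. Removing the first and last edges of a prime loop leaves such a path, and the first claim follows.

Since $d(g)$ and $\phi(g)$ are $O(|g|)$, the pressure is finite near $(\theta(t),t)$, and so continuous there. The sum over $\A^*$ converges exactly when $P<0$. So $P(\theta(t),t)=0$.
\end{proof}

\begin{theorem}[Central Limit Theorem]\label{main}
Let $G$ be a non-elementary hyperbolic group, let $d\in\D(G)$ have Patterson-Sullivan measure $\nu$, and let $\phi$ be quasi-additive.
\begin{enumerate}
\item The Manhattan curve $\theta$ is $C^2$ on $\R$.
\item If $\phi$ is not a bounded distance from a multiple of $d$, then $\theta''>0$ everywhere. Otherwise $\theta$ is affine.
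\item Put $E=\theta'(0)$ and $\sigma^2=\theta''(0)$. If $\xi$ has law $\nu$, then
$$R^{-1/2}\bigl(\phi(\xi_R)-RE\bigr)\to N(0,\sigma)$$
in distribution as $R\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $e$ and $\sigma^2(\cdot)$ refer to the Gibbs measure of $\psi_{\theta(t),t}$ on sequences of prime loops. By Theorem~\ref{pressure} and Lemma~\ref{inducing}, $P$ is $C^2$ near $(\theta(t),t)$, and $\partial P/\partial s=-e(d)<0$. The implicit function theorem shows that $\theta$ is $C^2$, with
\begin{equation}\label{derivatives}
\theta'(t)=\frac{e(\phi)}{e(d)},\qquad\theta''(t)=\frac{\sigma^2(\phi-\theta'(t)d)}{e(d)} .
\end{equation}
The function $\phi-\theta'(t)d$ has mean zero. So if $\theta''(t)=0$, it is bounded on $\A^*$ by Proposition~\ref{variance}, and hence on $G$ by \eqref{thick}. If $\phi$ is a bounded distance from a multiple of $d$, then $\theta$ is affine by its definition. This proves (1) and (2).

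Now take $t=0$, and let $\mu$ be the Gibbs measure, so that $\mu(w)\asymp e^{-h\,d(w)}$. An infinite sequence of prime loops spells a geodesic ray, with an endpoint $\xi$. Let $w_k$ be the product of the first $k$ loops, and let $k(R)$ be the first $k$ with $d(w_k)\ge R$. Then $k(R)/R\to1/e(d)$ in probability. The length of a prime loop has an exponential tail. So with probability tending to $1$, the point $\xi_R$ is within $O(\log R)$ of $w_{k(R)}$, and
$$\phi(\xi_R)-RE=(\phi-Ed)(w_{k(R)})+O(\log R).$$
By the convergence to Brownian motion in Theorem~\ref{pressure}, and by \eqref{derivatives}, the limit in (3) holds under any probability measure absolutely continuous with respect to $\mu$.

Let $\mu'$ be the law of $\xi$ under $\mu$. If $\xi$ lies in the shadow of $g$, then the ray begins with one of boundedly many edge paths, each ending a bounded distance from $g$. Sum \eqref{gibbs} over the ways to continue such a path until it first reaches $o$. Using $\sum z_n<\infty$, we see that the shadow has $\mu'$-measure $O(e^{-h\,d(g)})$. By \S~\ref{PS} and a covering argument, $\mu'$ is absolutely continuous with respect to $\nu$. Let $\Omega$ be the set where its density is positive. Then $\nu(\Omega)>0$, and (3) holds for $\nu$ conditioned on any subset of $\Omega$ of positive measure.

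We finish by using ergodicity at infinity, as in \cite{CF}. For fixed $g$, the points $(g\xi)_R$ and $g\,\xi_R$ are a bounded distance apart. Since $\phi$ is Lipschitz on both sides, $\phi((g\xi)_R)-\phi(\xi_R)$ is bounded. Since $g$ preserves the class of $\nu$, statement (3) holds for $\nu$ conditioned on any subset of $g\Omega$ of positive measure. By ergodicity the countably many sets $g\Omega$ cover almost all of $\partial G$.
\end{proof}

If $\phi$ is a quasimorphism, then $\phi(g)+\phi(g^{-1})$ is bounded. So $\theta$ is even and $E=0$, and $\sigma>0$ whenever $\phi$ is unbounded. If $\phi$ is a second element of $\D(G)$, then $\sigma>0$ unless the two metrics are proportional up to a bounded error. The next statement does not mention the boundary.

\begin{corollary}\label{balls}
Let $g$ be uniformly distributed in the $d$-ball of radius $R$. The laws of $R^{-1/2}(\phi(g)-RE)$ are tight as $R\to\infty$. There is a $C$ such that each of their limits lies between $C^{-1}N(0,\sigma)$ and $C\,N(0,\sigma)$.

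In particular, for $d,d_*\in\D(G)$ there is an $E$ with the following property. For every $\epsilon>0$ there is a $K$ such that, for large $R$, a proportion at least $1-\epsilon$ of this ball satisfies $|d_*(g)-E\,d(g)|\le K\sqrt R$.
\end{corollary}
\begin{proof}
Divide the ball into shells $R-(j+1)r<d\le R-jr$, where $r$ is a large constant. The shadows of the elements of one shell have bounded overlap, and those of the outer shell cover $\partial G$. If $g$ is in the $j$th shell, its shadow has measure $\asymp e^{hjr}e^{-hR}$, and $\phi(\xi_R)=\phi(g)+O(j+1)$ on this shadow. Since the ball has $\asymp e^{hR}$ elements, the claims follow from Theorem~\ref{main} by summing over $j$.
\end{proof}

\begin{remark}
The passage to prime loops works in any strongly connected finite digraph, with the number of edges in place of $d$. So on any irreducible subshift of finite type, the pressure is $C^2$ along finite-dimensional families of potentials with Bowen's property, and the central limit theorem holds for all of their Gibbs measures.
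\end{remark}

\section{Examples}

In this section $G$ is the free group on $a,b$, with its standard word length. Let $\psi$ be a quasi-additive function on $G$ with $\psi(g)=\psi(g^{-1})$ and $\psi(g)\asymp|g|$. Adding a large constant to $\psi$ away from the identity gives an element of $\D(G)$.

\begin{example}\label{ball_example}
Let $\phi$ be the exponent sum of $a$. For $g\ne1$, let $d(g)=|g|+11$ if $|\phi(g)|>\sqrt{|g|}$, and let $d(g)=|g|+10$ otherwise. Then $d\in\D(G)$. The ball of radius $n+10$ consists of the words shorter than $n$, together with those words of length $n$ for which $|\phi|\le\sqrt n$. The limiting density of $\phi/\sqrt n$ therefore jumps at $\pm1$. So the constant $C$ in Corollary~\ref{balls} cannot always be $1$.
\end{example}

\begin{theorem}\label{sharp}
Let $\omega$ be a positive function with $\omega(\delta)\to0$ as $\delta\to0$. There is a $d_*\in\D(G)$ such that the Manhattan curve of the word metric and $\phi=-d_*$ does not satisfy $|\theta''(t)-\theta''(t')|=O(\omega(|t-t'|))$ on $[1,2]$.
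\end{theorem}
\begin{proof}
We construct symmetric functions $\psi_j$, each a sum over subwords of bounded length. Put
$$\theta_j(t)=\lim_n\frac1n\log\sum_{|g|=n}e^{-t\psi_j(g)} .$$
This function is analytic, and the associated Gibbs measure is a mixing Markov chain. Let $\psi_0(g)$ be $|g|$ plus the number of letters $a^{\pm1}$ in $g$.

Given $\psi_{j-1}$, put $e=-\theta_{j-1}'(1)$ and $\sigma^2=\theta_{j-1}''(1)$. Let $\epsilon=\epsilon_j=10^{-j}$, let $L=L_j$ be large, and define
$$\psi_j(g)=\psi_{j-1}(g)+\frac\epsilon L\sum_y\cos Y(y),\qquad Y(y)=\frac{\psi_{j-1}(y)-Le}{\sigma\sqrt L}.$$
The sum is over the subwords $y$ of $g$ of length $L$. The new term has defect at most $\epsilon$ for reduced products, and is at most $\epsilon|g|/L$ in absolute value. So each $\psi_j$ grows faster along the powers of $a$ than along those of $b$, and $\sigma>0$ at every stage. The $\psi_j$ converge to a quasi-additive function, which defines $d_*$. We have $|\theta-\theta_j|\le2\sum_{i>j}\epsilon_i/L_i$ on $[1,2]$.

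Take $t=1+s/(\sigma\sqrt L)$ with $s$ fixed, and use the Gibbs measure of $-t\psi_{j-1}$. As $L\to\infty$, the central limit theorem for Markov chains gives $Y\to N(-s,1)$. Hence $\E\cos Y\to e^{-1/2}\cos s$. We claim that
$$0\le L\bigl(\theta_j(t)-\theta_{j-1}(t)\bigr)+t\epsilon\,\E\cos Y\le t^2\epsilon^2+o(1).$$
The lower bound is Jensen's inequality. For the upper bound, sort the subwords by position modulo $2L$ and use H\"older's inequality. Within one class the subwords are separated by $L$ letters, so they are independent up to a factor $1+o(1)$ each. Hoeffding's lemma then gives the claim.

Form the third finite difference at $s=0,\pi,2\pi,3\pi$. For $\cos s$ it is $-8$, and for $\theta_{j-1}$ it is $o(1/L)$. So if $L_j$ is large, and the later $L_i$ are much larger, the third difference of $\theta$ with step $\delta=\pi/(\sigma\sqrt L)$ is at least $\epsilon/L$ in absolute value. Hence $\theta''$ differs by at least $\epsilon\sigma^2/\pi^2$ at two points of $[1,2]$ at distance $\delta$. This number is fixed before $L_j$ is chosen, so we can make it exceed $j\,\omega(\delta)$.
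\end{proof}

\section{$\psi$-mixing sequences}

Let $(X_i)$ be a strictly stationary sequence of real random variables. It is {\em $\psi$-mixing} if
$$\psi_{\rm mix}(n)=\sup\left|\frac{{\bf P}(A\cap B)}{{\bf P}(A){\bf P}(B)}-1\right|$$
tends to zero. Here the supremum is over events of positive probability, where $A$ depends on $(X_i)_{i\le0}$ and $B$ depends on $(X_i)_{i\ge n}$. Such a sequence is $\varphi$-mixing. Moreover, $L^2$ functions of these two half-lines have correlation at most $\psi_{\rm mix}(n)$; see \cite{Bradley}.

\begin{theorem}\label{ibragimov}
Let $(X_i)$ be strictly stationary and $\psi$-mixing, with mean zero and finite variance. Put $S_n=X_1+\dots+X_n$. Then $\Var(S_n)/n$ converges. If $\Var(S_n)$ is unbounded, the limit $\sigma^2$ is positive and $n^{-1/2}S_n\to N(0,\sigma)$ in distribution.
\end{theorem}
\begin{proof}
Suppose first that a stationary $L^2$ sequence $(Y_i)$ has $\psi_{\rm mix}(1)\le\epsilon\le1/2$. Rounding its values to a fine grid gives a quasi-Bernoulli process with $\Delta\le C\epsilon$. Apply Proposition~\ref{variance} with $D=0$, both to the rounded values and to the difference of two roundings. Letting the mesh tend to zero, we find that
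\begin{equation}\label{nearly}
\lim_n\frac1n\Var(Y_1+\dots+Y_n)\ \text{ exists and equals }\ (1+O(\epsilon))\Var(Y_1).
\end{equation}

Now choose $L$ with $\psi_{\rm mix}(L)\le\epsilon$, and let $\xi_0,\xi_1,\dots$ be the sums of the $X_i$ over consecutive blocks of length $L$. Let $T_0,T_1,T_2$ be the sums of the $\xi_i$ with $i<3n$ in the three residue classes modulo $3$. Then
$$\Var(S_{3nL})=\sum_{i<j}\Var(T_i+T_j)-\sum_i\Var(T_i).$$
Each term on the right omits every third block. So \eqref{nearly} applies to it, up to end effects, with $Y_i$ either one block or the sum of two adjacent blocks. Hence $\Var(S_n)/n$ converges, and its limit satisfies
$$L\sigma^2=\Var(\xi_0)+2\Cov(\xi_0,\xi_1)+O(\epsilon)\Var(\xi_0).$$

If $\Var(S_n)$ is unbounded, we can choose $L$ with $\Var(\xi_0)$ as large as we like. Shifting $\xi_1$ by a fixed amount $n_0$ with $\psi_{\rm mix}(n_0)\le\epsilon$ shows that $|\Cov(\xi_0,\xi_1)|\le2\epsilon\Var(\xi_0)$ for such $L$. Taking $\epsilon$ small gives $\sigma>0$.

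Finally, Peligrad \cite{Peligrad} proved that a centered, strictly stationary, $\varphi$-mixing sequence with finite variance and $\liminf\Var(S_n)/n>0$ satisfies the central limit theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Birkhoff} G. Birkhoff, {\em Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem{BH} M. Bj\"orklund and T. Hartnick, {\em Biharmonic functions on groups and limit theorems for quasimorphisms along random walks}, Geom. Topol. 15 (2011).

\bibitem{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, {\em Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{Bowen} R. Bowen, {\em Some systems with unique equilibrium states}, Math. Systems Theory 8 (1974).

\bibitem{Bradley} R. Bradley, {\em Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surv. 2 (2005).

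\bibitem{CF} D. Calegari and K. Fujiwara, {\em Combable functions, quasimorphisms, and the central limit theorem}, Ergodic Theory Dynam. Systems 30 (2010).

\bibitem{Cannon} J. Cannon, {\em The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984).

\bibitem{Cantrell} S. Cantrell, {\em Statistical limit laws for hyperbolic groups}, arXiv:1905.08147.

\bibitem{CCCR} S. Cantrell, P. Carrasco, E. Corso and F. Rodriguez Hertz, {\em The moduli space of quasimorphisms on subshifts and its pressure geometry}, arXiv:2610.26778.

\bibitem{CP} S. Cantrell and M. Pollicott, {\em Central limit theorems for Green metrics on hyperbolic groups}, arXiv:2404.11512.

\bibitem{CT} S. Cantrell and R. Tanaka, {\em The Manhattan curve, ergodic theory of topological flows and rigidity}, Geom. Topol. 29 (2025).

\bibitem{CRH} P. Carrasco and F. Rodriguez-Hertz, {\em Thermodynamic formalism for quasimorphisms: bounded cohomology and statistics}, arXiv:2504.06054.

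\bibitem{Coornaert} M. Coornaert, {\em Mesures de Patterson-Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem{GTT} I. Gekhtman, S. Taylor and G. Tiozzo, {\em Central limit theorems for counting measures in coarse negative curvature}, Compos. Math. 158 (2022).

\bibitem{GMM} S. Gou\"ezel, F. Math\'eus and F. Maucourant, {\em Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).

\bibitem{Heurteaux} Y. Heurteaux, {\em Estimations de la dimension inf\'erieure et de la dimension sup\'erieure des mesures}, Ann. Inst. H. Poincar\'e Probab. Statist. 34 (1998).

\bibitem{Ibragimov} I. Ibragimov, {\em A note on the central limit theorem for dependent random variables}, Theory Probab. Appl. 20 (1975).

\bibitem{IL} I. Ibragimov and Yu. Linnik, {\em Independent and stationary sequences of random variables}, Wolters-Noordhoff, 1971.

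\bibitem{KP} J.-P. Kahane and J. Peyri\`ere, {\em Sur certaines martingales de Benoit Mandelbrot}, Adv. Math. 22 (1976).

\bibitem{KO} H. Kesten and G. O'Brien, {\em Examples of mixing sequences}, Duke Math. J. 43 (1976).

\bibitem{Peligrad} M. Peligrad, {\em An invariance principle for $\varphi$-mixing sequences}, Ann. Probab. 13 (1985).

\end{thebibliography}

\end{document}
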